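\documentclass[review]{elsarticle}

\usepackage{amsmath,amssymb}
\biboptions{authoryear}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\par\noindent{\it Proof.}}{\hfill$\square$\par\medskip}

\def\d{\,\mathrm{d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\1{\mathbb{I}}
\def\tr{\operatorname{tr}}
\def\op{\mathrm{op}}

\begin{document}

\begin{frontmatter}

\title{Revisiting the Stein--Str\"omberg bound for maximal functions in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the weak type $(1,1)$ constant of the centered maximal operator of an $n$-dimensional normed space. The general bound $O(n\log n)$ dates from 1983, and it is an open problem whether the logarithm is needed.

We show that the logarithm can be removed when small Gaussian shifts of the unit ball create little entropy. The proof uses a tree of random shifts and a property of all symmetric convex bodies: two subsets of almost full exponential volume nearly overlap after a translation.

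As a consequence, the constant is $O(n\log\log n)$ in every space of finite cotype, so the classical bound cannot be sharp for spaces that do not contain $\ell_\infty^k$ with growing $k$. It is $O(n)$ for every orthogonally invariant matrix norm, including the operator norm. The problem for arbitrary norms remains open.
\end{abstract}

\begin{keyword}
Convex bodies, Cotype, Entropy, Maximal function, Random shift, Weak type inequality
\MSC[2020] 42B25 \sep 46B07 \sep 52A23
\end{keyword}

\end{frontmatter}

\section{Introduction}

This paper deals with the dependence of the Hardy--Littlewood maximal inequality on the dimension. Let $\|\cdot\|$ be a norm on $\R^n$, $n\ge3$, with unit ball $K$, and let
\begin{align*}
M_Kf(x)=\sup_{s>0}\frac1{|sK|}\int_{x+sK}|f(y)|\d y .
\end{align*}
By $w(K)$ we mean the smallest constant such that $\lambda|\{M_Kf>\lambda\}|\le w(K)\|f\|_1$ for all $f$ and all $\lambda>0$.

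The standard estimate is $w(K)\le Cn\log n$ \citep{SS1983}. Its two factors have different origins. Averages with radii in ratio $1+1/n$ are comparable, so about $n$ radii matter between $s$ and $2s$. Radii in ratio larger than $n$ hardly interact, which leaves about $\log n$ such ranges. \citet{NT2010} made this reasoning precise in metric measure spaces and proved that $n\log n$ is sharp in that generality. They pointed out that an improvement for normed spaces must therefore use their geometry, and that the semigroup method which works for Euclidean balls does not appear to be available for other norms.

For the Euclidean ball, \citet{SS1983} obtained $O(n)$, and \citet{SpSt2026} lowered this to $O(\sqrt n\log n)$. For the cube, \citet{Aldaz2011} showed that $w(K)$ is unbounded, and \citet{IS2013} gave a lower bound of order $n^{1/4}$. This contrasts with the $L^2$ norm of $M_K$, which is bounded independently of $K$ and $n$ \citep{Bourgain1986}. We know of no published improvement of $n\log n$ for spaces of finite cotype, or for the operator norm.

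Here we use the fact that the $\log n$ ranges of radii compete for the same mass. Once a part of $f$ has contributed to the level set at some radius, it is well spread out at that scale. We show that its averages at much larger radii then vary slowly, provided that $K$ satisfies an entropy condition. This gives
\begin{align*}
w(K)\le Cq\,n\log(qC_q\log n)
\end{align*}
for every norm and every $q\ge2$, where $C_q$ is the cotype $q$ constant. It also gives $w(K)\le Cn$ for all orthogonally invariant norms on square matrices, where $n$ is the number of entries. We do not remove the logarithm for all norms.

One ingredient concerns convex bodies only. In a uniformly convex body, two large subsets are close to each other. This can be proved by the Pr\'ekopa--Leindler inequality, see \citet{Maurey1991} and \citet{ABV1998}. The statement fails for the cube, but we prove that it holds for every symmetric body if a translation is allowed. We combine their method with the ellipsoids of \citet{Pisier1989} and with conditioning on a Gaussian observation. Such conditioning underlies the stochastic localization of \citet{Eldan2013}, and related stability questions were studied by \citet{EK2014}.

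Section 2 introduces the entropy condition and proves the maximal inequality under it. The condition is verified for the two classes of norms in Section 3, and Section 4 discusses what is left. The results (A1)--(A7) that we quote from the literature are stated in \ref{app}.

\section{Description of methods}

Throughout, $c$ and $C$ are absolute constants and $a\lesssim b$ means $a\le Cb$. Given a scalar product on $\R^n$, we write $|x|$ for its norm, $\B$ for its unit ball and $g,g',\dots$ for independent standard Gaussian vectors. The density of $\sqrt T g$ is $\gamma_T$. Differential entropy, mutual information and relative entropy are denoted by $h$, $I$ and $D(\cdot\|\cdot)$.

\subsection{Smoothing of the unit ball}

\subsubsection{Soft edge}

Let $N(x)=2n(\|x\|-1)_+$ and let $U$ be a random vector with density $k=e^{-N}/\int e^{-N}$. Integrating over the values of $\|x\|$ and using $(1+u)^{n-1}\le e^{nu}$, we get $|K|\le\int e^{-N}\le2|K|$ and $\P(N(U)>a)\le e^{-a/2}$. Hence
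\begin{align}\label{soft}
\1_K/|K|\le2k,\qquad \E N(U)\le2,\qquad \E\|U\|^2\lesssim1 .
\end{align}
The function $N$ is convex, and $|\langle\nabla N,z\rangle|\le2n\|z\|$ almost everywhere.

\subsubsection{Gaussian shifts}

Let $W_t=U+tg$ have density $p_t$ and score $S_t=-\nabla\log p_t$. Then $S_t(W_t)=\E[\nabla N(U)\mid W_t]$. The entropy created by the shift is
\begin{align*}
\Delta(t)=h(U+tg)-h(U).
\end{align*}
By (A4), $\Delta$ is a concave function of $t^2$ and
\begin{align}\label{fisher}
\E|S_t(W_t)|^2\le\min\{2\Delta(t),n\}/t^2 .
\end{align}

Let $W$ be $U$ or $W_t$, let $S$ be its score, and put $W'=W+\sigma g'$. The conditional law of $W$ given $W'$ has score $S(w)+(w-W')/\sigma^2$. For a bounded smooth function $\chi$ with bounded gradient, integration by parts gives
\begin{align}
\E[\nabla\chi-\chi S\mid W']&=\sigma^{-2}\,\E[\chi\,(W-W')\mid W'],\label{parts1}\\
\E[\langle\nabla\chi-\chi S,W-W'\rangle\mid W']&=\E[\chi\,(|g'|^2-n)\mid W'],\label{parts2}
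\end{align}
where $\chi$, $\nabla\chi$ and $S$ are evaluated at $W$.

By convexity, $\langle\nabla N(U),U-z\rangle\ge-N(z)$. Together with \eqref{parts2} for $W=U$ and $\chi=1$, this yields
\begin{align}\label{sign}
\langle S_t(W_t),W_t-z\rangle\ge-N(z)-|R_t(W_t)|\quad\text{for all }z\in\R^n ,
\end{align}
where $R_t(W_t)=\E[|g|^2-n\mid W_t]$ satisfies $\E|R_t(W_t)|\le\sqrt{2n}$.

\subsubsection{Shape of the unit ball}

Let $L\ge2$ and $0<\alpha\le1$. We say that $K$ is \textit{$(L,\alpha)$-regular} if there is a scalar product for which
\begin{align}\label{regular}
\E|U|^2\le n,\qquad \Delta(t)\le Lnt^{1+\alpha}\quad\text{for }1/n\le t\le1 .
\end{align}
If we only know that $\E|U|^2\le an$ with $a\ge1$, we may replace $g$ by $\sqrt a\,g$. By concavity this replaces $L$ by $aL$.

\subsection{Overlap of shifted sets}

Regularity is not assumed in this subsection. The following theorem is the geometric ingredient mentioned in the introduction.

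\begin{theorem}\label{T1}
Let $K$ be a symmetric convex body, $1/n\le\varepsilon\le1$ and $\delta=\varepsilon^{1/7}$.
\begin{itemize}
\item[(i)] If $A,B\subset K$ are compact and $|A|,|B|\ge e^{-\varepsilon n}|K|$, there is $v\in\R^n$ with
$|A\cap(B+v+4\delta K)|\ge e^{-C\delta n}|K|$.
\item[(ii)] If every closed half-space containing a point $b$ meets $K$ in volume at least $e^{-\varepsilon n}|K|$, then $b=v+z$, where $z\in12\delta K$ and $|K\cap(K+v)|\ge e^{-C\delta n}|K|$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) We use the scalar product from (A2), and put $T=\delta^{-3}$ and $\gamma=\gamma_T$. Cover $K$ by $m\le e^{c\delta n}$ Euclidean balls of radius $\sqrt n/\delta$ with centers $a_j$. Let $X$ be uniform on $A$, let $p$ be the density of $Y=X+\sqrt Tg$, and let $p^*=m^{-1}\sum_j\gamma(\cdot-a_j)$. By Markov's inequality, $p^*(Y)\le4p(Y)$ with probability at least $3/4$. If $a$ is a center nearest to $X$, then $|X-a|^2/T\le\delta n$. Hence, with probability at least $3/4$,
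\begin{align*}
\log\frac{\gamma(Y-X)}{\gamma(Y-a)}=\frac{|X-a|^2}{2T}+\frac{\langle X-a,g\rangle}{\sqrt T}\le2\delta n .
\end{align*}
So $\gamma(Y-X)\le\Lambda p(Y)$ with probability at least $1/2$, where $\Lambda=4e^{(c+2)\delta n}$. In other words, $\int F\ge|A|/2$ for
\begin{align*}
A_y=\{x\in A:\gamma(y-x)\le\Lambda p(y)\},\qquad F(y)=\int_{A_y}\gamma(y-x)\d x .
\end{align*}

Let $\rho=4\delta^2\sqrt n$, so that $\rho^2/(8T)=2\varepsilon n$. Suppose that
\begin{align}\label{suppose}
|A\cap(B+v+\rho\B)|\le|A|/(4\Lambda)\quad\text{for all }v .
\end{align}
Fix $y,y'$ and let $A'=A_y\setminus(B+y-y'+\rho\B)$. By \eqref{suppose},
\begin{align*}
\int_{A'}\gamma(y-x)\d x\ge F_0(y):=\big(F(y)-|A|p(y)/4\big)_+ .
\end{align*}
For $x\in A'$ and $x'\in B$, the vectors $y-x$ and $y'-x'$ are at distance at least $\rho$. The parallelogram law gives
\begin{align*}
\gamma\Big(\frac{y+y'}2-\frac{x+x'}2\Big)\ge e^{2\varepsilon n}\sqrt{\gamma(y-x)\gamma(y'-x')} .
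\end{align*}
Since $(x+x')/2\in K$, the Pr\'ekopa--Leindler inequality in $x,x'$ shows that
\begin{align*}
(\gamma*\1_K)\Big(\frac{y+y'}2\Big)\ge e^{2\varepsilon n}\sqrt{F_0(y)\,(\gamma*\1_B)(y')} .
\end{align*}
We apply the inequality again, in $y,y'$, and use $\int F_0\ge|A|/4$. This gives $|K|\ge e^{\varepsilon n}|K|/2$, which is false. Thus \eqref{suppose} fails for some $v$. By (A2), $\rho\B$ is covered by $e^{c\delta n}$ translates of $4\delta K$, and one of them proves (i).

(ii) Let $C$ be the constant in (i). By (A1), the set
\begin{align*}
\mathcal C=\{v:|K\cap(K+v)|\ge e^{-(C+4)\delta n}|K|\}
\end{align*}
is compact and convex. Let $\theta$ be a linear functional with $\max_K\theta=1$. Apply (i) to $A=K\cap\{\theta\ge\theta(b)\}$ and $B=K\cap\{\theta\le0\}$. The resulting intersection is non-empty, so $\theta(b)\le\theta(v)+4\delta$. It is contained in both $(1+4\delta)K$ and $(1+4\delta)K+v$, so $v'=v/(1+4\delta)$ belongs to $\mathcal C\subset2K$. Hence $\theta(b)\le\theta(v')+12\delta$. As $\theta$ was arbitrary, $b\in\mathcal C+12\delta K$.
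\end{proof}

We need the following consequence. It says that the estimate of $U$ from a very noisy observation is almost tangent to the level set of $N$ through $U$.

\begin{theorem}\label{T2}
Assume that $\E|U|^2\le n$ and $1\le T\le n^2$. Let $Y=U+\sqrt Tg$, let $\nu_Y$ be the conditional density of $U$ given $Y$, and let $b(Y)$ be its mean. Then
\begin{align*}
\E|\langle\nabla N(U),b(Y)\rangle|\lesssim nT^{-1/18}.
\end{align*}
\end{theorem}

\begin{proof}
By \eqref{soft} the left side is $\lesssim n$, so we may assume that $T$ is large. Put
\begin{align*}
u=T^{1/18},\qquad \varepsilon=6u^2/\sqrt T=6u^{-7},\qquad K'=(1+u^2/n)K\cap u\sqrt n\,\B .
\end{align*}
Then $K'\subset2K$ and $\P(U\notin K')\le2/u^2$. Call $Y$ good if $\nu_Y(K')\ge9/10$ and $|Y|\le u\sqrt{2Tn}$. This fails with probability at most $21/u^2$. By \eqref{soft} and the Cauchy--Schwarz inequality, the other values of $Y$ contribute $\lesssim n/u$.

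Fix a good $Y$ and write $\nu=\nu_Y$. Up to an additive constant, $\log\nu(x)$ equals $-N(x)+\langle Y,x\rangle/T-|x|^2/(2T)$, which oscillates by at most $\varepsilon n$ on $K'$. Therefore
\begin{align}\label{flat}
0.9\,e^{-\varepsilon n}\le|K'|\,\nu\le e^{\varepsilon n}\quad\text{on }K' .
\end{align}
A half-space containing $b(Y)$ has $\nu$-measure at least $1/e$ by (A1). Its intersection with $K'$ thus has $\nu$-measure at least $1/4$ and volume at least $e^{-2\varepsilon n}|K'|$. Theorem~\ref{T1}(ii), applied to $K'$, gives $b(Y)=v+z$ with
\begin{align*}
\|z\|\lesssim1/u,\qquad |v|\le2u\sqrt n,\qquad |K'\cap(K'+v)|\ge e^{-Cn/u}|K'| .
\end{align*}
The vector $z$ contributes $\lesssim n/u$. To treat $v$, let
\begin{align*}
O(\tau)=\int\min\{\nu(x),\nu(x+\tau v)\}\d x=1-\tfrac12\|\nu-\nu(\cdot+\tau v)\|_1 .
\end{align*}
This function is log-concave by (A1). We have $O(0)=1$, and $O(1)\ge e^{-Cn/u}$ by \eqref{flat}. Letting $\tau\downarrow0$ in $O(\tau)\ge O(1)^\tau$, we obtain
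\begin{align*}
\int\big|\langle\nabla N(x)+(x-Y)/T,\,v\rangle\big|\,\nu(x)\d x\lesssim n/u .
\end{align*}
After averaging over $Y$, the term with $(x-Y)/T$ is at most $2un/\sqrt T\lesssim n/u$.
\end{proof}

\subsection{Single radius case}

Suppose now that $K$ is $(L,\alpha)$-regular and $n\ge16$, and use the scalar product from \eqref{regular}. We set
\begin{align*}
t_0=n^{-1+\alpha/4},\qquad V=U+\sqrt2\,t_0\,g .
\end{align*}
Averages with respect to the law of $sV$ can in general change with $s$ at rate $n$. The next theorem shows that the rate is much smaller if the averaged mass can be spread out by a small displacement.

\begin{theorem}\label{T3}
Let $n^{-1/2}\le\varepsilon\le1$. Let $(y,\Xi)$ be a pair of random vectors, independent of $V$, such that $\|\Xi\|\le\varepsilon$, $\E|\Xi|^2\le\varepsilon^2n$, and $y+\Xi$ has a density bounded by $H$. If $\varphi$ is measurable, $|\varphi|\le\1_\Omega$ and $0<H|\Omega|\le n^4$, then
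\begin{align*}
\frac{\mathrm d}{\mathrm ds}\E\varphi(y+sV)\Big|_{s=1}\lesssim n\,\frac L\alpha\,\varepsilon^{\alpha/36}.
\end{align*}
\end{theorem}

\begin{proof}
Let $\psi=\varphi*\gamma_{t_0^2}$. Then $|\psi|\le1$ and $|\nabla\psi|\le t_0^{-1}(\1_\Omega*\gamma_{t_0^2})^{1/2}$. In particular $|\nabla\psi|\le1/t_0$ everywhere, and $|\nabla\psi|\le1$ outside a set $\Omega'$ with $|\Omega'|\le n^2|\Omega|$. Writing $V=W_{t_0}+t_0g'$, we see that the derivative in question equals
\begin{align}\label{target}
\E\langle\nabla\psi(y+W_{t_0}),W_{t_0}\rangle
\end{align}
plus $\E[\varphi(y+V)(|g'|^2-n)]$, and the latter is at most $\sqrt{2n}$. Terms of order $\sqrt n$ are within the asserted bound. We estimate \eqref{target} in four steps.

\textit{Step 1: a tree of shifts.} Let $t_i=2^it_0$ and choose $M$ so that $t:=t_M$ lies in $(\sqrt\varepsilon/2,\sqrt\varepsilon]$. Then $2\le2^M\le n$ and $1/t_0\le2nt^\alpha$. Consider a binary tree with its root $o$ at level $M$ and its leaves at level $0$. There are $t/t_i$ nodes at level $i$.

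Independently of $(y,\Xi)$, we attach a vector $W^v$ to each node $v$. At the root, $W^o=U+tg$. Given the vector at a node of level $i+1$, the vectors at its two children are drawn independently from the conditional law of $W_{t_i}$ given $W_{t_i}+(t_{i+1}^2-t_i^2)^{1/2}g'$. Thus a path from a leaf to the root has the law of $W_{t_0}$ followed by independent Gaussian increments. We also set
\begin{align*}
T=2\varepsilon^{-\alpha/2},\qquad Y=W^o+(T-t^2)^{1/2}g'' .
\end{align*}

Let $\mathcal T$ be the list of the increments along all edges, ordered from the root downwards. Each increment depends on $W^o$ and the earlier increments only through the vector at its upper end. For an edge between levels $i+1$ and $i$, its mutual information with that vector is $\Delta(t_{i+1})-\Delta(t_i)$. The chain rule and \eqref{regular} give
\begin{align}\label{info}
I(\mathcal T;W^o)\le\sum_{i<M}\frac t{t_i}\Delta(t_{i+1})\lesssim\frac L\alpha\,nt^{1+\alpha}.
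\end{align}

\textit{Step 2: an average over the leaves.} For a leaf $v$ let $X^v=y+W^v$ and
\begin{align*}
\xi^v=\nabla\psi(X^v)+(1-\psi(X^v))\,S_{t_0}(W^v).
\end{align*}
Let $\xi_i$ be the conditional expectation of $\xi^v$ given $y$ and the vector $W'$ at its ancestor of level $i$. For $i\ge1$ we use \eqref{parts1} with $\chi=\psi(y+\cdot)-1$ and $\sigma^2=t_i^2-t_0^2$. The conditional covariance matrix of $W^v$ is at most $\sigma^2\,\mathrm{Id}$ by (A3), and $\E[W^v-W'\mid W']=-\sigma^2S_{t_i}(W')$. Hence
\begin{align}\label{cond}
|\xi_i|\le1/\sigma+2|S_{t_i}(W')| .
\end{align}
For $i=0$ this holds with $\sigma=t_0$. By \eqref{fisher} and \eqref{regular}, $\E|\xi_i|^2\lesssim t_i^{-2}+Lnt_i^{\alpha-1}$. The increments of these conditional expectations along different edges are orthogonal. So the mean $\bar\xi$ of $\xi^v$ over all leaves satisfies
\begin{align}\label{variance}
\E|\bar\xi|^2\le\sum_{i\le M}\frac{t_i}t\,\E|\xi_i|^2\lesssim\frac1{t\,t_0}+\frac L\alpha\,nt^{\alpha-1}\lesssim\frac L\alpha\,nt^{\alpha-1}.
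\end{align}

\textit{Step 3: a coupling.} Let $X=y+W^o$ and $\mathcal O=(X,\mathcal T)$. All the points $X^v$ are functions of $\mathcal O$. Let $\mathcal E$ be the event that $X^v\in\Omega'$ for some leaf $v$. Given $\mathcal T$, this event confines $X$ to a set of volume at most $n^3|\Omega|$.

Put $U^*=U-\Xi$, $Z=(U^*,g)$ and $r=k\otimes\gamma_1$. We have $X=(y+\Xi)+U^*+tg$ and $k(\cdot+\Xi)\le e^{2n\varepsilon}k$. Hence the density of $(X,Z)$ satisfies $p(x,z)\le He^{2n\varepsilon}r(z)$. With $p$ denoting the relevant joint or conditional density,
\begin{align*}
\log\frac{p(Z\mid\mathcal O)}{r(Z)}=\log\frac{n^3|\Omega|\,p(X,Z)}{r(Z)}+\log\frac{p(\mathcal T\mid X,Z)}{p(\mathcal T)}+\log\frac1{n^3|\Omega|\,p(X\mid\mathcal T)} .
\end{align*}
We integrate this over $\mathcal E$. The first term is at most $2n\varepsilon+7\log n$. The second has expectation $I(\mathcal T;(X,Z))\le I(\mathcal T;W^o)$, and its negative part has expectation at most $1$. The third contributes at most $1$, because $\log a\le a$. Since $\log n\lesssim n\varepsilon\le4nt^{1+\alpha}$, we get from \eqref{info}
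\begin{align}\label{dense}
\E\big[\1_{\mathcal E}\,D\big(p(Z\in\cdot\mid\mathcal O)\,\|\,r\big)\big]\lesssim\frac L\alpha\,nt^{1+\alpha}.
\end{align}

Next, $Y=U^*+tg+(T-t^2)^{1/2}g^*$ with $g^*=g''+(T-t^2)^{-1/2}\Xi$. By convexity of relative entropy, replacing $Z$ by $(Z,g^*)$ and $r$ by $r\otimes\gamma_1$ increases the left side of \eqref{dense} by at most $\E|\Xi|^2/2$. Under the reference law $r\otimes\gamma_1$, the conditional density of $U^*$ given $Y$ is the density $\nu_Y$ of Theorem~\ref{T2}. Data processing and the chain rule therefore give
\begin{align*}
\E\big[\1_{\mathcal E}\,D\big(p(U^*\in\cdot\mid\mathcal O,Y)\,\|\,\nu_Y\big)\big]\lesssim\frac L\alpha\,nt^{1+\alpha}.
\end{align*}
On $\mathcal E$, let $U'$ have conditional law $\nu_Y$ given $(\mathcal O,Y)$, coupled with $U^*$ as in (A3). Outside $\mathcal E$, let $U'=U$. Since $W^o=U^*+\Xi+tg$, and $Y$ has the law of $U+\sqrt Tg$, we obtain
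\begin{align}\label{distance}
\E|W^o-U'|^2\lesssim T\frac L\alpha\,nt^{1+\alpha},\qquad \E N(U')\le2\,\E N(U)\le4 .
\end{align}

\textit{Step 4: conclusion.} For every leaf, \eqref{target} equals
\begin{align}\label{split}
\E\langle\nabla\psi(X^v),W^v-U'\rangle+\E\langle\nabla\psi(X^v),U'\rangle .
\end{align}
We average both terms over the leaves. Since $0\le1-\psi\le2$, inequality \eqref{sign} gives
\begin{align*}
\langle\nabla\psi(X^v),W^v-U'\rangle\le{}&\langle\xi^v,W^v-W^o\rangle+\langle\xi^v,W^o-U'\rangle\\
&+2N(U')+2|R_{t_0}(W^v)| .
\end{align*}
The first summand on the right has expectation $O(\sqrt n)$ by \eqref{parts2}, and so have the last two. By \eqref{variance} and \eqref{distance}, the average of the second satisfies
\begin{align*}
\E\langle\bar\xi,W^o-U'\rangle\lesssim n\frac L\alpha\sqrt T\,t^\alpha\lesssim n\frac L\alpha\,\varepsilon^{\alpha/4}.
\end{align*}

In the second term of \eqref{split} we may replace $U'$ by $b(Y)$. On $\mathcal E$ this is exact, as $X^v$ is a function of $\mathcal O$. Outside $\mathcal E$ we have $|\nabla\psi(X^v)|\le1$, so the error is $O(\sqrt n)$. Finally,
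\begin{align*}
\E\langle\nabla\psi(X^v),b(Y)\rangle\le\E\langle\xi^v,b(Y)\rangle+2\,\E|\langle S_{t_0}(W^v),b(Y)\rangle| .
\end{align*}
The bound \eqref{cond} also holds with $Y$ and $\sqrt T$ in place of $W'$ and $t_i$. With \eqref{fisher} and $\E|b(Y)|^2\le n$, it shows that the first summand is $\lesssim n/\sqrt T$. As $S_{t_0}$ is a conditional expectation of $\nabla N$, Jensen's inequality and Theorem~\ref{T2} bound the second by $CnT^{-1/18}\lesssim n\varepsilon^{\alpha/36}$.
\end{proof}

\subsection{Case of all radii}

We can now prove the maximal inequality. The mass of $f$ is sorted by the radius at which it has first contributed substantially to the level set, and Theorem~\ref{T3} controls all larger radii.

\begin{theorem}\label{T4}
If $K$ is $(L,\alpha)$-regular, then
\begin{align*}
w(K)\le C\,\frac n\alpha\log\frac L\alpha .
\end{align*}
\end{theorem}

\begin{proof}
If $L/\alpha>n^{\alpha/300}$, the claim follows from the Stein--Str\"omberg bound. We therefore assume $L/\alpha\le n^{\alpha/300}$. Then $n\ge16$ and $\log n\le(300/\alpha)n^{\alpha/300}\le300\,n^{\alpha/150}$.

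Let $\kappa$ be the density of $V$. Since $\Delta(t_0)=\E D(k(\cdot-t_0g)\|p_{t_0})$, Pinsker's inequality gives
\begin{align}\label{tv}
\|\kappa-k\|_1\le\E\|k(\cdot-t_0g)-k(\cdot-t_0g')\|_1\le3\sqrt{\Delta(t_0)}\le3\sqrt L\,n^{-\alpha/4}\lesssim\frac1{\log n}.
\end{align}

Let $f\ge0$ and $F=\|f\|_1$. Denote by $\kappa_s$ the density of $sV$, and put $a_s=\kappa_s*f$ and $m=\lceil\log_2(2n)\rceil$. By (A5) and scaling, we only need to treat radii in $[1,n]$ and one fixed level $\lambda$. At the cost of a factor $e$, we round each radius up to a power of $1+1/n$. For these $O(n\log n)$ radii, \eqref{soft} bounds the averages by $2a_s$ plus error terms. By \eqref{tv}, the $L^1$ norms of the errors add up to $O(nF)$. It remains to estimate the volume of $\{\sup_{1\le s\le2^m}a_s>1\}$.

Let $\Omega_s=\{1/2<a_s\le1\}$, so that $|\Omega_s|\le2F$. As $a_s(x)$ is continuously differentiable in $s$, the volume to be estimated is at most
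\begin{align}\label{flux}
2F+2\int_1^{2^m}\!\!\int_{\Omega_s}|\partial_sa_s(x)|\d x\d s .
\end{align}
Differentiating the densities of $sU$ and $sg$, we find for bounded $\varphi$ that
\begin{align*}
s\,\frac{\mathrm d}{\mathrm ds}\E\varphi(sV)=\E\big[\varphi(sV)\big(\langle\nabla N(U),U\rangle-n+|g|^2-n\big)\big].
\end{align*}
Here $|\langle\nabla N(U),U\rangle|\le2n+N(U)$. Also, $\P(\|V\|>2)\lesssim1/\log n$ by \eqref{soft} and \eqref{tv}. With $\pi(y,s)=\P(y+sV\in\Omega_s,\ \|V\|\le2)$, it follows that for each $y\in\R^n$
\begin{align}\label{trivial}
\int_{\Omega_s}|\partial_s\kappa_s(x-y)|\d x\lesssim\frac ns\Big(\pi(y,s)+\frac1{\log n}\Big).
\end{align}

Let $\rho(y)$ be the first $\rho\le2^m$ with $\int_1^\rho\pi(y,s)\d s/s=1$, and let $\rho(y)=\infty$ if there is none. By \eqref{trivial}, the pairs $(y,s)$ with $s<4\rho(y)$ contribute $O(nF)$ to \eqref{flux}. For $1\le j\le m$ let $f_j=f\,\1\{2^{j-1}<\rho\le2^j\}$ and $F_j=\|f_j\|_1$. It is enough to bound the sum of
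\begin{align*}
Q_j=\int_{2^{j+1}}^{2^m}\int_{\Omega_s}|\partial_s\kappa_s*f_j|\d x\d s,\qquad j<m .
\end{align*}
By \eqref{trivial}, the inner integral is $\lesssim nF_j/s$. So the indices with $F_j<F/n^2$ contribute $O(F)$ in total.

Let $F_j\ge F/n^2$ and draw $y$ with density $f_j/F_j$. Given $y$, restrict the measure $s^{-1}\kappa(v)\d s\d v$ to the set
\begin{align*}
\{(s,v):1\le s\le\rho(y),\ y+sv\in\Omega_s,\ \|v\|\le2\}.
\end{align*}
This is a probability measure by the definition of $\rho(y)$. Draw $(s,v)$ from it and put $\Xi=sv$. Then
\begin{align*}
\|\Xi\|\le2^{j+1},\qquad \E|\Xi|^2\le\E|V|^2\int_1^{2^j}s\d s\le4^{j+1}n ,
\end{align*}
and the density of $y+\Xi$ is at most
\begin{align*}
\frac1{F_j}\int_1^{2^m}a_s\1_{\Omega_s}\frac{\d s}s\le H:=\frac m{F_j}.
\end{align*}
For every $s$ we have $H|\Omega_s|\le2mn^2\le n^4$, and this product is invariant under dilations. Fix $s\ge2^{j+1}$, dilate by $1/s$, and apply Theorem~\ref{T3} with $\varphi=\1_{\Omega_s}\operatorname{sign}(\partial_s\kappa_s*f_j)$ and $\varepsilon=\max\{2^{j+1}/s,n^{-1/2}\}$. Integrating over $s$, we obtain
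\begin{align*}
Q_j\lesssim nF_j\left(\int_0^1\min\Big\{1,\frac L\alpha\varepsilon^{\alpha/36}\Big\}\frac{\d\varepsilon}\varepsilon+\frac L\alpha\,n^{-\alpha/72}\log n\right)\lesssim F_j\,\frac n\alpha\log\frac L\alpha .
\end{align*}
The claim follows because $\sum_jF_j\le F$.
\end{proof}

\section{Examples}

\subsection{Spaces of finite cotype}

For $q\ge2$, let $C_q$ be the least constant such that
\begin{align*}
\Big(\sum_j\|x_j\|^q\Big)^{1/q}\le C_q\,\E\Big\|\sum_j\pm x_j\Big\|
\end{align*}
for all finite families $(x_j)$, the signs being independent and uniform. The scalar product in the following proof is chosen by a minimax argument, as in Pietsch's factorization theorem.

\begin{theorem}\label{T5}
For every norm on $\R^n$ and every $q\ge2$,
\begin{align*}
w(K)\le Cq\,n\log(qC_q\log n).
\end{align*}
\end{theorem}

\begin{proof}
We start with the scalar product in which $U$ has identity covariance. Since $k$ is a function of the norm, the covariance of $U$ is a bounded multiple of that of the uniform law on $K$. Write $\ell(B)=\E\|Bg\|$ for a matrix $B$. By (A6), $\ell(\mathrm{Id})\lesssim(\log n)^C$.

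Let $B$ be a random contraction with $\eta=\|\E BB^\top\|_\op>0$. Take $m=\lceil1/\eta\rceil$ independent copies $B_j$ and put $\Sigma=\sum_jB_jB_j^\top$. Given the $B_j$, the vector $\sum_jB_jg_j$ is Gaussian with covariance $\Sigma$. Jensen's inequality and the definition of $C_q$ give
\begin{align*}
\Big(\sum_j\ell(B_j)^q\Big)^{1/q}\le C_q\,\E\Big\|\sum_jB_jg_j\Big\|\le C_q\,\|\Sigma\|_\op^{1/2}\,\ell(\mathrm{Id}).
\end{align*}
By (A7), $\E\|\Sigma\|_\op^{q/2}\le(C(q+\log n))^{q/2}$. Hence, with $A=C\sqrt q\,C_q(\log n)^C\ge1$,
\begin{align*}
\E\,\ell(B)^q\le A^q/m\le A^q\,\|\E BB^\top\|_\op .
\end{align*}
The last norm is the maximum of $\E\tr(PBB^\top)$ over positive semidefinite $P$ with trace one. By the minimax theorem, a single such $P$ satisfies $\ell(B)^q\le A^q\tr(PBB^\top)$ for all contractions $B$.

Let $\Gamma=(\mathrm{Id}+nP)^{-1}$, so that $\Gamma^{1/2}P\Gamma^{1/2}\le\mathrm{Id}/n$. We pass to the scalar product whose standard Gaussian vector is $\Gamma^{1/2}g$. In it, $\E|U|^2=2n$ and
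\begin{align}\label{lowrank}
\E\|Bg\|\le A\big(\tr(BB^\top)/n\big)^{1/q}\quad\text{for every contraction }B .
\end{align}

Fix $0<t\le1$. Let $a$ and $\Sigma_t$ be the conditional mean and covariance of $U$ given $W_t$, and let $B_t=\mathrm{Id}-\Sigma_t/t^2$. Then $0\le B_t\le\mathrm{Id}$ by (A3), and $B_t=-t^2\nabla^2\log p_t(W_t)$. Integration by parts gives $B_t=\E[(U-a)\nabla N(U)^\top\mid W_t]$. Using the convex comparison in (A3), we get
\begin{align*}
\tr B_t^2=\E[\langle\nabla N(U),B_t(U-a)\rangle\mid W_t]\le2nt\,\E[\|B_tg'\|\mid W_t].
\end{align*}
By \eqref{lowrank} and Jensen's inequality, $\mu=\E\tr B_t^2/n$ satisfies $\mu\le2At\mu^{1/q}$. With $\alpha=1/q$, it follows that
\begin{align*}
\mu\le(2At)^{q/(q-1)}\le4A^2t^{1+\alpha}.
\end{align*}
In the notation of (A4), this reads $-J'(s)\le4A^2ns^{(\alpha-3)/2}$ for $s\le1$. As $J(1)\le n$ and $\alpha\le1/2$, two integrations give $\Delta(t)\lesssim A^2nt^{1+\alpha}$. Thus $K$ is $(CA^2,1/q)$-regular, and Theorem~\ref{T4} applies.
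\end{proof}

\begin{remark}
By the theorem of \citet{MP1976}, spaces with no subspace $2$-isomorphic to $\ell_\infty^k$ have some cotype $q$, with $q$ and $C_q$ depending only on $k$. For each fixed $k$, Theorem~\ref{T5} gives $w(K)=O(n\log\log n)$ for all such spaces.
\end{remark}

\subsection{Matrix norms}

The operator norm contains $\ell_\infty^d$ on the diagonal, so Theorem~\ref{T5} gives nothing new for it. Regularity comes here from the repulsion of singular values.

\begin{theorem}\label{T6}
Let $K$ be the unit ball of a norm on the real $d\times d$ matrices which is invariant under left and right multiplication by orthogonal matrices. Then $w(K)\le Cn$, where $n=d^2$.
\end{theorem}

\begin{proof}
Normalize the norm by $\|\mathrm{Id}\|=1$, so that $\tr|X|/d\le\|X\|\le\|X\|_\op$. We use the scalar product $d\tr(X^\top X')$. Its standard Gaussian matrix $G$ has independent entries of variance $1/d$. We have $\E\max_{X\in K}\langle G,X\rangle\le n\E\|G\|_\op\le2n$, so Urysohn's inequality gives $|K|^{1/n}\lesssim1$. The covariance of $U$ is scalar by invariance, and (A6) yields $\E|U|^2\lesssim n$.

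The singular values $\sigma_1<\dots<\sigma_d$ of $U$ have density proportional to
\begin{align*}
e^{-N(\operatorname{diag}\sigma)}\prod_{i<j}(\sigma_j-\sigma_i)(\sigma_j+\sigma_i).
\end{align*}
Translation in the direction $(i/d)_{i\le d}$ maps their domain into itself. The derivative of the density in this direction therefore has non-positive integral, which gives
\begin{align*}
\E\sum_{i<j}\frac{j-i}{d(\sigma_j-\sigma_i)}\le2n .
\end{align*}
Divide $[0,\infty)$ into intervals of length $\delta$, and let $m$ be the largest number of singular values in one interval. The sum above is at least $(m^3-m)/(6d\delta)$. Hence $\E\sqrt{m/d}\lesssim\delta^{1/6}+d^{-1/2}$.

We condition on $U$. By invariance of $G$, we may assume that $U=\operatorname{diag}\sigma$. Write $G=G'+G''$, where $G'$ consists of the entries $(i,j)$ for which $\sigma_i,\sigma_j$ lie in equal or adjacent intervals. Then $G'$ is a sum of three matrices. Each of them is formed by Gaussian blocks of size at most $m\times m$ in disjoint rows and columns. The usual bound for the norm of a Gaussian matrix, with Gaussian concentration, gives
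\begin{align*}
\E[\|G'\|_\op\mid U]\lesssim\sqrt{m/d}+\sqrt{(\log d)/d}.
\end{align*}
For the remaining pairs $(i,j)$ define
\begin{align*}
(A+B)_{ij}=\frac{G_{ij}+G_{ji}}{\sigma_j-\sigma_i},\qquad (A-B)_{ij}=\frac{G_{ij}-G_{ji}}{\sigma_j+\sigma_i},
\end{align*}
and set all other entries of $A$ and $B$ to zero. These matrices are skew-symmetric, and $AU-UB=G''$. The denominators are at least $\delta$ in absolute value. So the operator norms of $\delta A$, $\delta B$ and $G''$ have bounded second moments.

The curve $e^{tA}Ue^{-tB}$ has constant norm and derivative $e^{tA}G''e^{-tB}$. By Taylor's formula,
\begin{align*}
\|U+tG\|\le\|U\|+t\|G'\|_\op+\tfrac12t^2(\|A\|_\op+\|B\|_\op)\|G''\|_\op .
\end{align*}
Since $D(p_t\|k)\ge0$, we have $\Delta(t)\le\E N(U+tG)-\E N(U)$. Therefore
\begin{align*}
\Delta(t)\lesssim n\big(t\delta^{1/6}+t\sqrt{(\log d)/d}+t^2/\delta\big).
\end{align*}
Taking $\delta=t^{6/7}$ gives $\Delta(t)\lesssim nt^{8/7}$ for $1/n\le t\le1$. Thus $K$ is $(C,1/7)$-regular, and Theorem~\ref{T4} applies.
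\end{proof}

\section{Discussion}

We have examined whether the factor $\log n$ in the Stein--Str\"omberg inequality is needed for normed spaces. It can be replaced by $\log\log n$ in all spaces of finite cotype, and it can be dropped for all orthogonally invariant matrix norms. A sequence of norms for which $n\log n$ is the true order would have to contain copies of $\ell_\infty^k$ with $k\to\infty$.

Two questions are not settled here. The first is whether the factor $\log\log n$ in Theorem~\ref{T5} can be removed. It comes only from the logarithms in (A6) and (A7).

The second is the case of an arbitrary norm. For the cube with its usual scalar product, $\Delta(t)$ is of order $nt$, which corresponds to $\alpha=0$. All levels of the tree then contribute equally to \eqref{info} and \eqref{variance}, and the product of these two quantities is no longer small compared with $n^2$. Theorems~\ref{T1} and~\ref{T2} hold for every symmetric convex body, so the main missing step is a substitute for Theorem~\ref{T3} in this borderline case.

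\begin{thebibliography}{99}

\bibitem[Aldaz(2011)]{Aldaz2011}
Aldaz, J.M., 2011. The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity with the dimension. Ann. of Math. 173, 1013--1023.

\bibitem[Arias-de-Reyna et~al.(1998)]{ABV1998}
Arias-de-Reyna, J., Ball, K., Villa, R., 1998. Concentration of the distance in finite dimensional normed spaces. Mathematika 45, 245--252.

\bibitem[Bizeul and Klartag(2025)]{BK2025}
Bizeul, P., Klartag, B., 2025. Distances between non-symmetric convex bodies: optimal bounds up to polylog factors. arXiv preprint.

\bibitem[Bobkov and Ledoux(2000)]{BL2000}
Bobkov, S.G., Ledoux, M., 2000. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. Geom. Funct. Anal. 10, 1028--1052.

\bibitem[Bourgain(1986)]{Bourgain1986}
Bourgain, J., 1986. On high dimensional maximal functions associated to convex bodies. Amer. J. Math. 108, 1467--1476.

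\bibitem[Brascamp and Lieb(1976)]{BL1976}
Brascamp, H.J., Lieb, E.H., 1976. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. J. Funct. Anal. 22, 366--389.

\bibitem[Eldan(2013)]{Eldan2013}
Eldan, R., 2013. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. Geom. Funct. Anal. 23, 532--569.

\bibitem[Eldan and Klartag(2014)]{EK2014}
Eldan, R., Klartag, B., 2014. Dimensionality and the stability of the Brunn--Minkowski inequality. Ann. Sc. Norm. Super. Pisa Cl. Sci. 13, 975--1007.

\bibitem[Harg\'e(2004)]{Harge2004}
Harg\'e, G., 2004. A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. Probab. Theory Related Fields 130, 415--440.

\bibitem[Iakovlev and Str\"omberg(2013)]{IS2013}
Iakovlev, A.S., Str\"omberg, J.-O., 2013. Lower bounds for the weak type $(1,1)$ estimate for the maximal function associated to cubes in high dimensions. Math. Res. Lett. 20.

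\bibitem[Klartag and Lehec(2025)]{KL2025}
Klartag, B., Lehec, J., 2025. Affirmative resolution of Bourgain's slicing problem using Guan's bound. Geom. Funct. Anal. 35.

\bibitem[Lov\'asz and Vempala(2007)]{LV2007}
Lov\'asz, L., Vempala, S., 2007. The geometry of logconcave functions and sampling algorithms. Random Structures Algorithms 30, 307--358.

\bibitem[Maurey(1991)]{Maurey1991}
Maurey, B., 1991. Some deviation inequalities. Geom. Funct. Anal. 1, 188--197.

\bibitem[Maurey and Pisier(1976)]{MP1976}
Maurey, B., Pisier, G., 1976. S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach. Studia Math. 58, 45--90.

\bibitem[Naor and Tao(2010)]{NT2010}
Naor, A., Tao, T., 2010. Random martingales and localization of maximal inequalities. J. Funct. Anal. 259, 731--779.

\bibitem[Pisier(1989)]{Pisier1989}
Pisier, G., 1989. A new approach to several results of V. Milman. J. Reine Angew. Math. 393, 115--131.

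\bibitem[Spector and Stockdale(2026)]{SpSt2026}
Spector, D., Stockdale, C.B., 2026. The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$. arXiv:2609.05377.

\bibitem[Stein and Str\"omberg(1983)]{SS1983}
Stein, E.M., Str\"omberg, J.-O., 1983. Behavior of maximal functions in $\R^n$ for large $n$. Ark. Mat. 21, 259--269.

\bibitem[Tropp(2012)]{Tropp2012}
Tropp, J.A., 2012. User-friendly tail bounds for sums of random matrices. Found. Comput. Math. 12, 389--434.

\bibitem[Villani(2000)]{Villani2000}
Villani, C., 2000. A short proof of the ``concavity of entropy power''. IEEE Trans. Inform. Theory 46, 1695--1696.

\end{thebibliography}

\appendix
\section{Results quoted from the literature}\label{app}

\begin{itemize}
\item[(A1)] If non-negative measurable functions satisfy $f_0((x+x')/2)\ge\sqrt{f_1(x)f_2(x')}$ for all $x,x'$, then $\int f_0\ge(\int f_1\int f_2)^{1/2}$ (Pr\'ekopa--Leindler). Marginals of log-concave functions are log-concave. See \citet{BL1976} for both. A closed half-space containing the mean of a log-concave probability density has mass at least $1/e$ \citep{LV2007}.

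\item[(A2)] For every symmetric convex body $K\subset\R^n$ there is a scalar product with the following property. For all $u\ge1$, $K$ is covered by $e^{cn/u}$ translates of $u\sqrt n\,\B$, and $\sqrt n\,\B$ is covered by $e^{cn/u}$ translates of $uK$ \citep{Pisier1989}.

\item[(A3)] Let $X$ have a density $\nu$ such that $\nu(x)e^{|x|^2/(2\sigma^2)}$ is log-concave. Then $\operatorname{cov}X\le\sigma^2\,\mathrm{Id}$ \citep{BL1976}, and $\E\Phi(X-\E X)\le\E\Phi(\sigma g)$ for convex $\Phi$ \citep{Harge2004}. Moreover, any $X^*$ with law $\nu^*$ can be coupled with $X$ so that $\E|X^*-X|^2\le2\sigma^2D(\nu^*\|\nu)$ \citep{BL2000}.

\item[(A4)] Let $J(s)=\E|S_{\sqrt s}(W_{\sqrt s})|^2$. Then $J(s)\le n/s$ and
\begin{align*}
\Delta(t)=\frac12\int_0^{t^2}J(s)\d s,\qquad J'(s)=-\E\tr\big[(\nabla^2\log p_{\sqrt s}(W_{\sqrt s}))^2\big],
\end{align*}
see \citet{Villani2000}.

\item[(A5)] Let $w_0(K)$ be the weak type $(1,1)$ constant of the maximal operator with radii restricted to $[1,n]$. Then $w(K)\lesssim1+w_0(K)$. This is the localization theorem of \citet{NT2010}, applied to a normed space.

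\item[(A6)] If $g$ is a centered Gaussian vector with the covariance of the uniform law on $K$, then $\E\|g\|\le C(\log n)^C$ \citep{BK2025}. A log-concave density $k$ on $\R^n$ with covariance $\Sigma$ satisfies $(\det\Sigma)^{1/2}\sup k\le C^n$ \citep{KL2025}.

\item[(A7)] If $X_j$ are independent $n\times n$ matrices with $0\le X_j\le\mathrm{Id}$ and $\|\sum_j\E X_j\|_\op\le2$, then $\P(\|\sum_jX_j\|_\op\ge u)\le n(2e/u)^u$ for $u\ge2e$ \citep{Tropp2012}.
\end{itemize}

\end{document}
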